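\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{fullpage}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pol}{\operatorname{Pol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notat}[thm]{Notation}

\numberwithin{equation}{section}

\begin{document}

\title[Quantum Groups and Free Absorption]
{Free Orthogonal Quantum Groups Absorb Generalized Circular Elements}
\author{Claude}
\date{Autonomous unpublished manuscript}


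\begin{abstract}
We show that the von Neumann algebra of every non-Kac free orthogonal quantum group $O_F^+$ of size at least three freely absorbs the almost-periodic free Araki-Woods factor with the same modular spectrum. It follows that $L^\infty(O_F^+)$ is a free product of diffuse algebras exactly when $F$ is not unitary. We also show that, in contrast with the Kac case, these quantum groups have non-inner cocycles in the regular representation.
\end{abstract}
\maketitle

\section{Introduction}\label{section:intro}

The coordinates of a large free quantum group behave like free Gaussian variables. Banica and Collins \cite{BaCo} proved that the rescaled generators of $O_N^+$ converge to a free semicircular family. Van Daele and Wang \cite{VaWa} introduced deformations $O_F^+$, indexed by matrices $F\in \mathrm{GL}_N(\C)$ with $F\bar F=\pm1$, whose Haar state is a trace only when $F$ is unitary (the \emph{Kac} case). For these, Brannan and Kirkpatrick \cite{BrKi} identified the limit variables as Shlyakhtenko's generalized circular elements, which generate the almost-periodic free Araki-Woods factors \cite{Sh}.

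These are statements about moments in a limit. They lead to a question about a single quantum group: how much of this free structure is present in $L^\infty(O_F^+)$ itself? For $N\ge3$ this algebra shares many properties with free Araki-Woods factors. It has the completely contractive approximation property \cite{DeFrYa}, it is strongly solid \cite{Ca}, and it is a full factor when $\|F\|^2\le \Tr(F^*F)/\sqrt5$ \cite{VaVe}. For the unitary quantum groups $U_F^+$ of size two, De Commer \cite{De} obtained an actual isomorphism with a free Araki-Woods factor. In the orthogonal case, however, the evidence points the other way. Vergnioux \cite{Ve} showed that the first $L^2$-cohomology of $O_N^+$ vanishes. Brannan and Vergnioux \cite{BrVe} and Elzinga \cite{El} then showed that all the Kac algebras are strongly $1$-bounded, so that they are not free products of diffuse algebras. We know of no free product decomposition of $L^\infty(O_F^+)$, $N\ge3$, in the literature.

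The main result of this paper is that this rigidity disappears as soon as the Haar state $h$ fails to be a trace. Let $Q=F^*F$, let $\Gamma_F<\R_+^*$ be the group generated by the eigenvalues of $Q\otimes Q^{-1}$, and let $(T_{\Gamma_F},\varphi)$ be the almost-periodic free Araki-Woods factor attached to this group. In Theorem \ref{thm:main} we prove that for every $N\ge3$ and every non-unitary $F$,
\[
\big(L^\infty(O_F^+),h\big)\;\cong\;\big(L^\infty(O_F^+),h\big)*\big(T_{\Gamma_F},\varphi\big).
\]
The generalized circular system which approximates the generators in \cite{BrKi} therefore has an exact, freely complemented copy inside $L^\infty(O_F^+)$. No largeness assumption is needed: $N$ may equal $3$, and $F$ may be arbitrarily close to a unitary matrix. Together with the results on the Kac case, this determines which of the algebras $L^\infty(O_F^+)$ are free products of diffuse algebras (Corollary \ref{cor:dichotomy}). We do not decide whether $L^\infty(O_F^+)$ is itself a free Araki-Woods factor, but Remark \ref{rem:open} reduces that question to free complementation.

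The source of the dichotomy is cohomological. Functions on the boundary of the quantum Cayley tree \cite{VaVe} narrowly fail to give square-summable cocycles, and in the Kac case this cannot be repaired. In Theorem \ref{thm:cocycle} we show that in the non-Kac case an arbitrarily small correction produces a non-inner cocycle with exponential decay. The obstruction to making the correction would be a functional obeying a KMS condition for $Q$ and dominated by one obeying a KMS condition for $Q^{-1}$. The gap between classical and quantum dimension forces such a functional to vanish.

To pass from a derivation to an isomorphism we follow the strategy of OpenAI's proof that the free group factors are isomorphic \cite{OA}, in the form given to it by Shlyakhtenko \cite{Sh26}. One rotates an element of the algebra onto an external free generator while barely moving the original generators, and then applies the Baire category theorem. The rotations come from state-preserving vector fields, as in \cite{Vo,Sh09}. The arguments of \cite{OA,Sh26} use a trace, polynomial derivations and free Haar unitaries, and we have none of these. We replace the long words in free unitaries by powers of one coefficient of the fundamental representation, which behave like isometries with very small range.

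The paper is organized as follows. Section \ref{section:prelim} collects the facts we need on generalized circular elements and on $O_F^+$. Section \ref{section:cocycles} constructs the cocycles, and Section \ref{section:flows} integrates them to flows on a free product. Section \ref{section:rotation} produces the rotations. Section \ref{section:absorption} contains the absorption theorem and its consequences.

\section{Preliminaries}\label{section:prelim}

Inner products are linear in the second variable, and $\odot$ is the algebraic tensor product. The letter $C$ denotes constants which may change from line to line and do not depend on the running indices.

\subsection{Generalized circular elements}

Let $\varphi$ be a faithful normal state on a von Neumann algebra and put $\|x\|_2=\varphi(x^*x)^{1/2}$. We call $x$ \emph{homogeneous of degree} $\deg x=\gamma>0$ if $\varphi(yx)=\gamma\varphi(xy)$ for all $y$. Degrees multiply, elements of different degrees are orthogonal, and
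\begin{equation}\label{eqn:degree}
\|x^*\|_2=\gamma^{-1/2}\|x\|_2,\qquad \|yx\|_2\le\gamma^{1/2}\|x\|\,\|y\|_2 .
\end{equation}

A \emph{generalized circular element of degree $\gamma$} is an element $c$ distributed like $\ell(\xi)+\gamma^{-1/2}\ell(\eta)^*$, where $\ell(\xi),\ell(\eta)$ are the creation operators of two orthonormal vectors on a full Fock space. Thus $\varphi(c^*c)=1$ and $\varphi(cc^*)=\gamma^{-1}$. For a countable group $\{1\}\ne\Gamma<\R_+^*$, let $(T_\Gamma,\varphi)$ be generated by a free sequence of such elements with degrees in $\Gamma$, each degree occurring infinitely often. By \cite[Section 6]{Sh}, this is the unique almost-periodic free Araki-Woods factor whose modular point spectrum is $\Gamma$.

Let $c$ have degree $\gamma$, and let $(P,\varphi)=(M,h)*W^*(c)$. For $\zeta=\sum y_i\otimes y_i'\in M\odot M$ write $\zeta\#X=\sum y_iXy_i'$ and
\[
|\zeta|_r=\Big\|\sum_{i,j}y_i'^*\,h(y_i^*y_j)\,y_j'\Big\|^{1/2},\qquad
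|\zeta|_l=\Big\|\sum_{i,j}y_i\,h(y_i'y_j'^*)\,y_j^*\Big\|^{1/2}.
\]
Since $c$ is the sum of a creation and an annihilation operator over $M$, we have
\begin{equation}\label{eqn:khintchine}
\|\zeta\#c\|_2=\|\zeta\|_{L^2(M)\otimes L^2(M)},\qquad \|\zeta\#c\|\le|\zeta|_r+\gamma^{-1/2}|\zeta|_l .
\end{equation}
For words $A,B$ in $c$, $c^*$ and elements of $M$, the free Wick formula reads
\begin{equation}\label{eqn:wick}
\varphi(AcB)=\sum_{A=A_1c^*A_2}\varphi(A_2)\varphi(A_1B)+\gamma^{-1}\sum_{B=B_1c^*B_2}\varphi(B_1)\varphi(AB_2).
\end{equation}
Orthogonalizing by the number of letters $c,c^*$ gives $L^2(P)=\bigoplus_{k\ge0}\mc H_k$. The space $\mc H_k$ is a sum of $2^k$ rescaled copies of $L^2(M)^{\otimes(k+1)}$, and the component in $\mc H_k$ of a word $z_0c^{\sharp}z_1\cdots c^{\sharp}z_k$, where each $c^\sharp$ is $c$ or $c^*$, is $z_0\otimes\dots\otimes z_k$.

\subsection{The quantum groups $O_F^+$}

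We refer to \cite{Wo,Ba,BrKi} for the facts in this subsection. Let $N\ge3$ and $F\bar F=\varsigma1$, where $\varsigma=\pm1$. By \cite{BiDeVa} we may assume that $Fe_i=a_ie_{\bar i}$, where $i\mapsto\bar i$ is an involution and the $a_i$ are real with $a_ia_{\bar i}=\varsigma$. Then $Q$ is diagonal with entries $Q_i=a_i^2=Q_{\bar i}^{-1}$. The Hopf $*$-algebra $\A=\Pol(O_F^+)$ is generated by the entries of a unitary matrix $[u_{ij}]$ with $u_{ij}^*=(a_j/a_i)u_{\bar i\bar j}$. In particular
\begin{equation}\label{eqn:Qrelation}
\sum_kQ_k^{-1}u_{ik}^*u_{jk}=\delta_{ij}Q_i^{-1}.
\end{equation}
We write $\Delta(z)=z_{(1)}\otimes z_{(2)}$, $\epsilon$ and $S$ for the coproduct, counit and antipode. We put $M=L^\infty(O_F^+)$ and $L^2=L^2(M,h)$.

Let $H=\C^N$ and $t=\sum a_ie_i\otimes e_{\bar i}$. The irreducible representations act on the spaces $H_n\subset H^{\otimes n}$ of vectors killed by $t^*$ on every pair of adjacent legs. Let $P_n$ be the projection onto $H_n$, and write $Q$ also for $Q^{\otimes n}$, which preserves $H_n$. If $\Tr Q=q+q^{-1}$ with $0<q<1$, then
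\[
d_n:=\Tr(Q^{\pm1}P_n)=q^{-n}\,\frac{1-q^{2n+2}}{1-q^2}.
\]
For words $I,J$ of length $n$ put $u_{IJ}=u_{i_1j_1}\cdots u_{i_nj_n}$, and for $\xi,\eta\in H^{\otimes n}$ put $u(\xi,\eta)=\sum\xi_I\eta_Ju_{IJ}$. We have $u(P_n\xi,\eta)=u(\xi,P_n\eta)$. The algebra $\A$ is the orthogonal sum of the spaces $\A_n=\operatorname{span}u(H_n,H_n)$, and we call $n$ the \emph{length}. Let $u_{\mu\nu}$ be the coefficients in a real orthonormal basis of $H_n$ consisting of eigenvectors of $Q$. They are mutually orthogonal, so are their adjoints, and
\begin{equation}\label{eqn:schur}
h(u_{\mu\nu}^*u_{\mu\nu})=Q_\mu^{-1}/d_n,\qquad h(u_{\mu\nu}u_{\mu\nu}^*)=Q_\nu/d_n,\qquad \deg u_{\mu\nu}=(Q_\mu Q_\nu)^{-1}.
\end{equation}
The degrees that occur form the group $\Gamma_F$.

\begin{notat}
Except in Corollary \ref{cor:dichotomy}, we assume that $F$ is not unitary, that is, $\Tr Q>N$. Together with $N\ge3$, this gives
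\begin{equation}\label{eqn:standing}
q^n\dim H_n\to0,\qquad q\|Q\|<1,\qquad q+\sqrt q<1 .
\end{equation}
We label the basis so that $\beta:=Q_1<1$ and $2\notin\{1,\bar1\}$. We put $\hat u_{ij}=(Q_i/q)^{1/2}u_{ij}$.
\end{notat}

A word $J$ is \emph{reduced} if it contains no adjacent pair $j\bar j$. In that case $e_J\in H_{|J|}$. The \emph{reduced length} of a word is the length left after cancelling all such pairs. By \eqref{eqn:schur}, the monomials $\hat u_{IJ}=\hat u_{i_1j_1}\cdots\hat u_{i_nj_n}$ with $I$ and $J$ both reduced are mutually orthogonal, and
\begin{equation}\label{eqn:monomial}
1\ge\|\hat u_{IJ}\|_2^2=q^{-n}/d_n\longrightarrow1-q^2\qquad(n\to\infty).
\end{equation}

\begin{lem}\label{lem:words}
\begin{enumerate}
\item If $J$ has reduced length $s$, then $u_{IJ}\perp\A_n$ for all $n<s$.
\item If $J_1J_2\cdots J_s$ is reduced and $y_r=u(\xi_r,e_{J_r})$, then $\|y_1\cdots y_s\|_2\le C^s\prod_r\|y_r\|_2$.
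\end{enumerate}
\end{lem}

\begin{proof}
(1) The component of $u_{IJ}$ in $\A_n$ is a sum of terms $u(\xi,Te_J)$, where $T:H^{\otimes|J|}\to H^{\otimes n}$ is an intertwiner. By \cite{Ba}, $T$ is a combination of Temperley-Lieb diagrams. Each diagram caps off at least $|J|-n$ letters, and it kills $e_J$ unless these letters cancel.

(2) We may take $\xi_r\in H_{|J_r|}$. The product is $u(P(\xi_1\otimes\dots\otimes\xi_s),e_{J_1\cdots J_s})$, where $P=P_{|J_1\cdots J_s|}$. Apply \eqref{eqn:schur} and $1\le q^nd_n\le C$.
\end{proof}

\subsection{Creation operators}

On $\mc F=\bigoplus_nH_n$ define $\ell_i\xi=P_{n+1}(e_i\otimes\xi)$ and $r_i\xi=P_{n+1}(\xi\otimes e_i)$. Let $f$ act on $H_n$ as the scalar $f_n=d_{n-1}/d_n$, with $f_0=0$. Then $0\le q-f_n\le Cq^{2n}$. Wenzl's recursion $P_n\otimes1-P_{n+1}=f_n(P_n\otimes1)(1\otimes tt^*)(P_n\otimes1)$ and its mirror image give the following relations (compare \cite{HaNe}):
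\begin{gather}
\ell_i^*\ell_j=\delta_{ij}-a_ia_jf\ell_{\bar i}\ell_{\bar j}^*,\qquad r_i^*r_j=\delta_{ij}-a_{\bar i}a_{\bar j}fr_{\bar i}r_{\bar j}^*,\label{eqn:toeplitz}\\
\sum_i\ell_i\ell_i^*=\sum_ir_ir_i^*=1-P_0,\qquad\sum_ia_ir_{\bar i}r_i=0.\notag
\end{gather}
The same recursion shows that, for $\xi,\eta\in H_n$,
\begin{equation}\label{eqn:rightmult}
u(\xi,\eta)u_{ij}=u(r_i\xi,r_j\eta)+f_na_{\bar i}a_{\bar j}\,u(r_{\bar i}^*\xi,r_{\bar j}^*\eta),
\end{equation}
and there is a mirror formula for $u_{ij}u(\xi,\eta)$. Identify $\bigoplus_nH_n\otimes H_n$ with $L^2$ by the unitary $\xi\otimes\eta\mapsto d_n^{1/2}u(Q^{1/2}\xi,\eta)$. The mirror formula then says that left multiplication is given by
\begin{equation}\label{eqn:leftmult}
u_{ij}=Q_i^{-1/2}\big(f^{1/2}\ell_i\otimes\ell_j+a_ia_j\,\ell_{\bar i}^*f^{1/2}\otimes\ell_{\bar j}^*\big).
\end{equation}

\section{Cocycles in the regular representation}\label{section:cocycles}

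We regard a sequence $\psi=(\psi_n)$ with $\psi_n\in\mc B(H_n)$ both as a block diagonal operator on $\mc F$ and as the functional on $\A$ given by $\psi(u(\xi,\eta))=\xi^t\psi_n\eta$ for $\xi,\eta\in H_n$. A \emph{cocycle} is a linear map $Y:\A\to L^2$ with $Y(zz')=zY(z')+Y(z)\epsilon(z')$. It is \emph{inner} if $Y(z)=z\Psi-\epsilon(z)\Psi$ for some $\Psi\in L^2$.

\begin{thm}\label{thm:cocycle}
Let $0<\eps<1/2$. There are a self-adjoint block diagonal operator $\psi$ commuting with $Q$, and a cocycle $Y$, with the following properties.
\begin{enumerate}
\item $\|\psi-\ell_2\ell_2^*\|<\eps$.
\item $\langle y,Y(z)\rangle=\psi(y^*z)-\psi(y^*)\epsilon(z)$ for all $y,z\in\A$.
\item For some $\theta>0$, the component $Y_{ij}^m$ of $Y(u_{ij})$ in $\A_m$ satisfies $\|Y_{ij}^m\|_2\le Ce^{-\theta m}$.
\end{enumerate}
The cocycle $Y$ is not inner.
\end{thm}

\subsection{A linear system}

Put $\varrho=\bigoplus_nq^{-n}Q^{-1}|_{H_n}$, and let $\K$ be the Hilbert space of block matrices $X$ over $\mc F$ with finite norm for $\langle X',X\rangle=\Tr(X\varrho X'^*)$. The weight $Q^{-1}$ is dictated by \eqref{eqn:schur}: for any sequence $\psi$,
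\begin{equation}\label{eqn:plancherel}
\sup\big\{|\psi(y^*)|^2:y\in\A_n,\ \|y\|_2\le1\big\}=d_n\Tr(\psi_nQ^{-1}\psi_n^*)=q^nd_n\|\psi_n\|_\K^2 .
\end{equation}
Left and right multiplication by $r_i$, $r_i^*$ and $f$ are bounded on $\K$. We say that an operator has \emph{shift} $d$ if it maps each $H_n$ into $H_{n+d}$ and commutes with $Q$. Let $\K_d\subset\K$ be the subspace of such operators. The involution $X\mapsto X^*$ is a multiple of an antiunitary from $\K_d$ to $\K_{-d}$.

Define
\begin{gather*}
\Phi(X)=\sum_ir_iXr_i^*,\qquad\Theta_+(X)=\sum_ia_{\bar i}r_iXr_{\bar i},\qquad\Theta_-(X)=\Theta_+(X^*)^*,\\
\Sigma_+(X)=-\varsigma\,\Phi(X)f,\qquad\Sigma_-(X)=-\varsigma f\,\Phi(X).
\end{gather*}
The relations \eqref{eqn:toeplitz} give
\begin{equation}\label{eqn:Phi-r}
\Phi(X)r_j=r_jX-a_{\bar j}\Theta_+(X)r_{\bar j}^*f,\qquad r_j^*\Phi(X)=Xr_j^*-a_{\bar j}fr_{\bar j}\Theta_-(X).
\end{equation}
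Multiplying the first identity on the left by $a_jr_{\bar j}$ and summing over $j$, and then taking adjoints, we get
\begin{equation}\label{eqn:ThetaPhi}
\Theta_\pm\Phi=\Sigma_\pm\Theta_\pm .
\end{equation}
On each block, $\Phi^k(X)$ is a compression of $X\otimes P_k$. Hence
\begin{equation}\label{eqn:powerbounded}
\|\Phi^k(X)\|_\K^2\le q^{-k}d_k\|X\|_\K^2\le Cq^{-2k}\|X\|_\K^2\qquad(X\in\K_d).
\end{equation}
In particular $\Sigma_+$ and $\Sigma_-$ are power bounded on $\K_d$. The next proposition is the place where the Kac and non-Kac cases differ.

\begin{prop}\label{prop:surjective}
The operator $\mc D:\K_0\oplus\K_2\oplus\K_{-2}\to\K_2\oplus\K_{-2}$ given by
\[
\mc D(X,A_+,A_-)=\big(\Theta_+X+\Sigma_+A_+-A_+,\ \Theta_-X+\Sigma_-A_--A_-\big)
\]
is surjective.
\end{prop}

\begin{proof}
Suppose not. Then $\mc D^*$ tends to zero along a sequence of unit vectors. Passing to a Hilbert space ultrapower $\K^{\mc U}$, we obtain bounded functionals $\eta_\pm$ on $\K_{\pm2}^{\mc U}$, not both zero, such that
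\begin{equation}\label{eqn:eta}
\eta_\pm\circ\Sigma_\pm=\eta_\pm,\qquad\eta_+\circ\Theta_++\eta_-\circ\Theta_-=0\quad\text{on }\K_0^{\mc U}.
\end{equation}
The involution exchanges the two signs, so it is enough to show that $\eta_+=0$. By the mean ergodic theorem, the Ces\`aro means of $\Sigma_\pm$ converge strongly to an idempotent $E_\pm$ onto the space $\mc B_\pm\subset\K_{\pm2}^{\mc U}$ of fixed vectors, and $\eta_\pm=\eta_\pm\circ E_\pm$. So we fix $B\in\mc B_+$ and show that $\eta_+(B)=0$. Let $\mc R$ be the $*$-algebra generated by the $r_i$, and put $\tau=-\varsigma q$.

\emph{Step 1: fixed vectors commute with $\mc R$ up to scalars.} For every $k$ we have $B=\Sigma_+^kB$, so $B$ is represented by operators vanishing on $H_0,\dots,H_{k-1}$. Therefore, on the $\mc R$-bimodule generated by $B$, the operator $f$ acts on either side as the scalar $q$, each $P_n$ acts as zero, and $\Sigma_\pm=\tau\Phi$. By \eqref{eqn:ThetaPhi} and \eqref{eqn:powerbounded},
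\[
\Theta_\pm B=\Theta_\pm(\tau\Phi)^kB=\tau^k(\tau\Phi)^k\Theta_\pm B\longrightarrow0 .
\]
Now \eqref{eqn:Phi-r} gives
\begin{equation}\label{eqn:central}
Br_j=\tau r_jB,\qquad r_j^*B=\tau Br_j^* .
\end{equation}
The same holds for elements of $\mc B_-$. In particular $\Sigma_\pm(Bz)=B\Phi(z)$ for $z\in\mc R$.

\emph{Step 2: $\eta_-$ drops out.} Let $z\in\mc R$ have shift $d=-4$, and let $B'\in\mc B_-$. Using $z\varrho=q^d\varrho z$ once and \eqref{eqn:central} twice,
\[
\langle B',Bz\rangle=q^d\langle B'z^*,B\rangle=q^d\tau^{-d}\langle B',zB\rangle=q^{-d}\langle B',Bz\rangle .
\]
Hence $Bz\perp\mc B_-$. This also applies to $\Sigma_-^k(Bz)=B\Phi^k(z)$, so $E_-(Bz)=0$ and $\eta_-(Bz)=0$.

\emph{Step 3: a KMS condition.} For $z\in\mc R$ of shift $0$ put $\omega(z)=\eta_+(Bz)$. Then $\omega\circ\Phi=\omega$ and $|\omega(z)|\le\|\eta_+\|\,\|Bz\|\le C\|z\|$. If $z$ has shift $-2$, then $\Theta_\pm(Bz)=\tau^{\mp1}B\Theta_\pm(z)$, so \eqref{eqn:eta} and Step 2 give $\omega(\Theta_+z)=0$. By \eqref{eqn:toeplitz},
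\[
\Theta_+(zr_{\bar j}^*)=a_{\bar j}r_jz-\varsigma a_j\Phi(zfr_j).
\]
It follows that
\begin{equation}\label{eqn:kms}
\omega(r_jz)=qQ_j\,\omega(zr_j)\qquad\text{whenever $r_jz$ has shift }0 .
\end{equation}

\emph{Step 4: conclusion.} Let $\mu$ run over an orthonormal basis of $H_k$ consisting of eigenvectors of $Q$, and put $r_\mu\xi=P_{n+k}(\xi\otimes\mu)$ for $\xi\in H_n$. These are contractions in $\mc R$, and $\sum_\mu r_\mu r_\mu^*$ is the projection onto $\bigoplus_{n\ge k}H_n$. Write this sum as $p+p'$, where $p$ collects the terms with $Q_\mu\le1$. Then $\eta_+(B)=\omega(p)+\omega(p')$. By \eqref{eqn:kms},
\[
|\omega(p)|=\Big|\sum_{Q_\mu\le1}q^kQ_\mu\,\omega(r_\mu^*r_\mu)\Big|\le Cq^k\dim H_k .
\]
The definition of $\varrho$ gives $\|Xr_\mu^*\|_\K^2\le q^{-k}Q_\mu^{-1}\|X\|_\K^2$. Since $0\le p'\le1$ and $p'$ commutes with $\varrho$, we get from \eqref{eqn:central} that
\[
\|Bp'\|^2\le\langle B,p'B\rangle=\sum_{Q_\mu>1}\|r_\mu^*B\|^2=q^{2k}\sum_{Q_\mu>1}\|Br_\mu^*\|^2\le q^k\dim H_k\,\|B\|^2 .
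\]
By \eqref{eqn:standing}, both $\omega(p)$ and $\omega(p')$ tend to zero as $k\to\infty$. Hence $\eta_+(B)=0$.
\end{proof}

\subsection{Correcting a boundary function}

\begin{proof}[Proof of Theorem \ref{thm:cocycle}]
Let $X^0\in\mc B(H_1)$ be the projection onto $e_2$, so that $\sum_k\Phi^k(X^0)=\ell_2\ell_2^*$. For an integer $R$ put $A_\pm^0=\sum_{k<R}\Sigma_\pm^k\Theta_\pm X^0$. Then
\[
Z:=\mc D(X^0,A_+^0,A_-^0)=(\Sigma_+^R\Theta_+X^0,\ \Sigma_-^R\Theta_-X^0)
\]
is bounded uniformly in $R$, and is supported on the blocks $H_n$ with $|n-R|\le2$. By Proposition \ref{prop:surjective} we can define
\[
(X,A_+,A_-)=(X^0,A_+^0,A_-^0)-\mc D^*(\mc D\mc D^*)^{-1}Z\in\ker\mc D .
\]
We use the argument of Combes and Thomas \cite{CoTh}. The operator $\mc D\mc D^*$ changes the block index $n$ by a bounded amount. So its conjugate by the weight $e^{\theta n}$ depends norm continuously on $\theta$, and is invertible for small $|\theta|$. Hence, for some $\theta>0$, the $n$-th block of the correction has $\K$-norm at most $Ce^{-\theta|n-R|}$, with $C$ and $\theta$ independent of $R$.

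Put $\psi=\sum_k\Phi^k(X)$, a finite sum on each $H_n$. The operator norm of a block $T\in\mc B(H_n)$ satisfies
\begin{equation}\label{eqn:opnorm}
\|T\|\le(q\|Q\|)^{n/2}\|T\|_\K ,
\end{equation}
and $\Phi$ is a contraction for the operator norm. Therefore
\[
\|\psi-\ell_2\ell_2^*\|\le C\sum_n(q\|Q\|)^{n/2}e^{-\theta|n-R|}.
\]
By \eqref{eqn:standing} this is less than $\eps$ for large $R$, which we now fix. Averaging $(X,A_+,A_-)$ with $(X^*,A_-^*,A_+^*)\in\ker\mc D$, we may assume that $\psi$ is self-adjoint. This proves (1).

We have $\psi=X+\Phi(\psi)$. By \eqref{eqn:ThetaPhi}, $\Theta_\pm\psi$ solves the equation $A=\Theta_\pm X+\Sigma_\pm A$, which determines $A$ block by block. So $\Theta_\pm\psi=A_\pm$, and \eqref{eqn:Phi-r} gives
\[
[\psi,r_j]=Xr_j-a_{\bar j}A_+r_{\bar j}^*f,\qquad[\psi,r_j^*]=-r_j^*X+a_{\bar j}fr_{\bar j}A_- .
\]
The blocks of these commutators thus decay exponentially in $\K$. By \eqref{eqn:rightmult} and \eqref{eqn:toeplitz}, the functional $y\mapsto\psi(yu_{ij})-\delta_{ij}\psi(y)$ corresponds to the block diagonal operator
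\[
r_i^*\psi r_j+a_{\bar i}a_{\bar j}fr_{\bar i}\psi r_{\bar j}^*-\delta_{ij}\psi=r_i^*[\psi,r_j]+a_{\bar i}a_{\bar j}fr_{\bar i}[\psi,r_{\bar j}^*].
\]
By \eqref{eqn:plancherel}, formula (2) therefore defines vectors $Y(u_{ij})\in L^2$ satisfying (3). The right side of (2) obeys the cocycle identity, so $Y(z)\in L^2$ for all $z\in\A$.

Suppose that $Y$ is inner, with vector $\Psi$, and put $\psi'(y^*)=\langle y,\Psi\rangle$. Then $\psi-\psi'$ vanishes on $\ker\epsilon$, so it is a multiple of $\epsilon$. By \eqref{eqn:plancherel} and \eqref{eqn:opnorm}, $\|\psi_n'\|\to0$. Hence $\psi_n$ approaches a scalar. This contradicts (1), because $\ell_2\ell_2^*$ has both $0$ and $1$ as eigenvalues on each $H_n$ with $n\ge1$.
\end{proof}

\section{Derivations and flows}\label{section:flows}

In this section $\psi$ and $Y$ are as in Theorem \ref{thm:cocycle}.

\subsection{The derivation associated to a cocycle}

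We make $L^2\otimes L^2$ an $\A$-bimodule by $a(y\otimes y')b=ay\otimes y'b$. Put $\kappa(y)=y_{(1)}\otimes S(y_{(2)})$, so that $\kappa(u_{\mu\nu})=\sum_\lambda u_{\mu\lambda}\otimes u_{\nu\lambda}^*$. By invariance of $h$, the map $\mathsf U(y\otimes y')=\kappa(y)y'$ is a unitary on $L^2\otimes L^2$, with inverse $a\otimes b\mapsto\Delta(a)(1\otimes b)$. Since $a\kappa(y)=\kappa(a_{(1)}y)a_{(2)}$, the formula
\[
\partial z=\kappa\big(Y(z_{(1)})\big)z_{(2)}
\]
defines a derivation $\partial:\A\to L^2\otimes L^2$.

Let $L(z)=\psi(z_{(1)})z_{(2)}$, that is, $L\,u(\xi,\eta)=u(\psi^t\xi,\eta)$. This is a bounded self-adjoint operator on $L^2$ which preserves lengths and degrees. Applying $\mathsf U^{-1}$ and Theorem \ref{thm:cocycle}(2), we obtain
\begin{gather}
(h(y\,\cdot\,)\otimes\id)\,\partial z=L(yz)-L(y)z,\label{eqn:slice}\\
\partial^*(a\otimes b)=aL(b)-L(a^*)^*b\qquad(a,b,y,z\in\A).\label{eqn:adjoint}
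\end{gather}

Because $\psi$ commutes with $Q$, the vector $Y_{ij}^m$ is a combination of coefficients $u_{\mu\nu}$ with $Q_\mu/Q_\nu=Q_i/Q_j$. It follows that $\partial$ preserves degrees. Moreover, for $y=\sum y_{\mu\nu}u_{\mu\nu}\in\A_m$, unitarity and \eqref{eqn:schur} give $|\kappa(y)|_r^2=\sum|y_{\mu\nu}|^2Q_\mu^{-1}/d_m$ and $|\kappa(y)|_l^2=\sum|y_{\mu\nu}|^2Q_\nu^{-1}/d_m$. Thus
\begin{equation}\label{eqn:kappa}
|\kappa(y)|_r=\|y\|_2,\qquad|\kappa(Y_{ij}^m)|_l\le Ce^{-\theta m}.
\end{equation}
In \eqref{eqn:slice} with $y\in\A_k$, only the components of the vectors $Y(z_{(1)})$ in $\A_k$ contribute. The Cauchy-Schwarz inequality for $|\cdot|_r$ therefore gives, for fixed $z\in\A$, the operator norm estimate
\begin{equation}\label{eqn:Lcommutator}
\|L(yz)-L(y)z\|\le o(1)\,\|y^*\|_2\qquad(y\in\A_k,\ k\to\infty).
\end{equation}

Put $\partial_mu_{ij}=\sum_k\kappa(Y_{ik}^m)u_{kj}\in\A_m\odot\A_{\le m+1}$. For $z=u(\xi,\eta)$ with $\xi,\eta\in H_n$, and $1\le s\le n$, define
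\[
\partial_{m,s}z=\sum_{I,J}\xi_I\eta_J\,u_{i_1j_1}\cdots(\partial_mu_{i_sj_s})\cdots u_{i_nj_n},\qquad\partial_mz=\sum_{s=1}^n\partial_{m,s}z .
\]
Then $\partial=\sum_m\partial_m$, and each $\partial_m$ preserves degrees.

\begin{lem}\label{lem:pieces}
For $z\in\A_n$ we have
\[
\|\partial_{m,s}z\|\le Ce^{-\theta m}\|z\|_2,\qquad\|\partial_mz\|\le C\sqrt{(m+1)n}\,e^{-\theta m}\|z\|_2 .
\]
The spaces $\partial_m\A_n$, $n\ge0$, are mutually orthogonal, and $\partial_m\A_n$ lies in the sum of the spaces $\A_{n'}\odot\A_{n''}$ with $n\le n'+n''\le n+2m$.
\end{lem}

\begin{proof}
Split a word as $I=I'i_sI''$. Then
\[
\mathsf U^{-1}\partial_{m,s}u(\xi,\eta)=\sum_Rz_R\otimes u(e_R,\eta),\qquad z_R=\sum_{I:\,I''=R''}\xi_I\,u_{I'R'}Y_{i_sr_s}^m .
\]
By \eqref{eqn:schur}, the square of the norm of this vector is at most $d_n^{-1}\|\eta\|^2\sum_RQ_R^{-1}\|z_R\|_2^2$. Summing over $R'$ by means of \eqref{eqn:Qrelation}, we bound this by
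\[
Ce^{-2\theta m}d_n^{-1}\|\eta\|^2\langle\xi,Q^{-1}\xi\rangle=Ce^{-2\theta m}\|u(\xi,\eta)\|_2^2 .
\]
Orthogonal vectors $\eta$ give orthogonal contributions, so the first inequality follows.

The first $s-1$ legs of $\xi$ lie in $H_{s-1}$, so $z_R$ only involves lengths between $s-1-m$ and $s-1+m$. Terms with $|s-s'|>2m$ are therefore orthogonal, which gives the second inequality. The second leg of $\mathsf U^{-1}\partial_mz$ lies in $\A_n$. This gives the orthogonality and the bound $n'+n''\ge n$. The upper bound is clear from the definition.
\end{proof}

\subsection{Integrating the derivation}

We use the following theorem of Bratteli and Haagerup \cite{BrHa}. Let $P$ be a von Neumann algebra with a cyclic and separating vector $\Omega$, and let $\mathsf H$ be a self-adjoint operator with $\mathsf H\Omega=0$ which commutes strongly with the modular operator. Suppose that the vectors $X\Omega$, where $X\in P$ preserves the domain of $\mathsf H$ and $[\mathsf H,X]\in P$, form a core for $\mathsf H$. Then $e^{it\mathsf H}Pe^{-it\mathsf H}=P$ for all $t\in\R$.

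\begin{prop}\label{prop:flow}
Let $b,b'\in\A$ be homogeneous, let $c$ be a generalized circular element of degree $\gamma=\deg b/\deg b'$, and let $(P,\varphi)=(M,h)*W^*(c)$. Put
\[
\delta(z)=(\deg b')^{-1/2}\,\partial z\,\#\,(b'cb^*),\qquad\chi=(\deg b')^{1/2}\big(b'^*L(b)-L(b')^*b\big).
\]
Let $\mc P$ be the $*$-algebra generated by $\A$ and $c$. There is a $*$-derivation $D:\mc P\to P$ with
\[
D(z)=\delta(z)+\delta(z^*)^*\quad(z\in\A),\qquad D(c)=-\chi ,
\]
and a one-parameter group $(\alpha_t)$ of $\varphi$-preserving automorphisms of $P$ such that $\frac d{dt}\alpha_t(X)=\alpha_t(DX)$ in $L^2(P)$ for all $X\in\mc P$.
\end{prop}

\begin{proof}
Write $\delta(z)=\tilde\delta(z)\#c$, where $\tilde\delta$ is obtained from $\partial$ by the map $y\otimes y'\mapsto(\deg b')^{-1/2}yb'\otimes b^*y'$. By \eqref{eqn:degree}, this map is bounded for the Hilbert space norm, for $|\cdot|_r$ and for $|\cdot|_l$. By \eqref{eqn:khintchine} and \eqref{eqn:kappa}, the series defining $\delta(u_{ij})$ converges in operator norm. So $\delta$ takes values in $P$. As $\mc P$ is the algebraic free product of $\A$ and $\C\langle c,c^*\rangle$, the derivation $D$ is well defined. It preserves degrees.

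\emph{Step 1: $\varphi\circ D=0$.} Extend $\tilde\delta$ to a derivation of $\mc P$ vanishing on $c$ and $c^*$. By \eqref{eqn:adjoint},
\begin{equation}\label{eqn:conjugate}
(\varphi\otimes\varphi)\tilde\delta(X)=\varphi(\chi^*X)
\end{equation}
for $X\in\A$. The same holds for all $X\in\mc P$, because by freeness both sides vanish on an alternating centered word that contains a factor from $\C\langle c,c^*\rangle$.

Let $X$ be a monomial, and write $\tilde\delta(A)=A'\otimes A''$ with summation understood. By \eqref{eqn:wick},
\[
\varphi(\tilde\delta(X)\#c)=\sum_{X=Ac^*B}\Big(\varphi(B')\varphi(AB'')+\gamma^{-1}\varphi(A'')\varphi(A'B)\Big).
\]
On the other hand, \eqref{eqn:conjugate} gives
\[
\varphi(A\chi^*B)=(\deg A)^{-1}\varphi(\chi^*BA)=(\deg A)^{-1}\Big(\varphi(B')\varphi(B''A)+\varphi(BA')\varphi(A'')\Big).
\]
Only terms with $\deg A''=1$ contribute to the last product, and for these $\deg A'=\gamma^{-1}\deg A$. So the two expressions agree:
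\[
\varphi(\tilde\delta(X)\#c)=\sum_{X=Ac^*B}\varphi(A\chi^*B).
\]
This says that $\varphi\circ D_1=0$, where $D_1$ is the derivation with $D_1|_\A=\delta$, $D_1(c)=0$ and $D_1(c^*)=-\chi^*$. Since $D(X)=D_1(X)+D_1(X^*)^*$, we get $\varphi\circ D=0$. Thus $D$ is skew-symmetric on $\mc P\subset L^2(P)$.

\emph{Step 2: $D$ is essentially skew-adjoint.} Let $\mathsf N$ act as $k+n_0+\dots+n_k$ on the copies of $\A_{n_0}\otimes\dots\otimes\A_{n_k}$ in $\mc H_k$, and let $\Pi_n$ be its eigenprojections. The space $\mc P$ is the algebraic sum of their ranges. The operator $D$ raises $k$ by at most one and changes its parity. By skew-symmetry $D=D_+-D_+^*$ on $\mc P$, where $D_+:\mc H_k\to\mc H_{k+1}$ is the sum of the $k+1$ operators that apply $D|_\A$ to one tensor leg.

Write $D_+=\sum_mD_{+,m}$ according to $\partial=\sum_m\partial_m$. The estimates of Lemma \ref{lem:pieces} hold for the pieces of $\delta$. By \eqref{eqn:degree} and preservation of degrees, they also hold for the pieces of $z\mapsto\delta(z^*)^*$. So $D_{+,m}$ changes $\mathsf N$ by at most $2m+C$. For $X\in\mc P\cap\mc H_k$, the Cauchy-Schwarz inequality gives
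\[
\|D_{+,m}X\|^2\le C(m+1)e^{-2\theta m}(k+1)\langle X,\mathsf NX\rangle\le C(m+1)e^{-2\theta m}\|(\mathsf N+1)X\|^2 .
\]
Hence $\|\Pi_{n'}D\Pi_n\|\le C(1+n+n')e^{-\theta'|n-n'|}$ for some $\theta'>0$.

Let $F_R=\min\{1,(2-\mathsf N/R)_+\}$. By the Schur test, the commutators $[D,F_R]$ are uniformly bounded, and they tend to zero strongly as $R\to\infty$. For $\eta$ in the domain of $D^*$ we have $F_R\eta\in\mc P$, $F_R\eta\to\eta$ and $DF_R\eta\to-D^*\eta$. So the closure $\bar D$ is skew-adjoint.

\emph{Step 3: automorphisms.} The operator $\mathsf H=-i\bar D$ kills $1$. It commutes strongly with the modular operator, since $D$ preserves degrees. The Leibniz rule gives $[\bar D,X]=D(X)\in P$ for $X\in\mc P$. The theorem of Bratteli and Haagerup now shows that $\alpha_t=\operatorname{Ad}e^{t\bar D}$ has the required properties.
\end{proof}

\section{Rotating onto a generalized circular element}\label{section:rotation}

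We now choose $b$ and $b'$ so that the flow of Proposition \ref{prop:flow} almost fixes the generators and rotates an element of $\A$ onto $c$.

\begin{notat}
Put $v=\hat u_{11}$ and $w=\hat u_{22}$. Thus $\deg v=\beta^{-2}>1$ and $\beta^{-1}v^*=\hat u_{\bar1\bar1}$.
\end{notat}

\subsection{Powers of a generator}

\begin{lem}\label{lem:powers}
\begin{enumerate}
\item We have $\sup_k\|v^k\|<\infty$. If $y\in\A_{\le n}$ and $v^{*k}y\perp\A_{<n+k-2s}$, then $\|v^{*k}y\|_2\le C\beta^{k-s}\|y\|_2$.
\item The limit $G=\lim_kv^{*k}v^k$ exists in norm, and $h(G)=1-q^2$. Put $G_i=Gv^i$ and $G_{-i}=v^{*i}G$ for $i\ge0$. For $p\in\A$ and $s,s'\in\Z$, the sequence $v^{*(k+s)}p\,v^{k+s'}$ converges in norm to a finite linear combination of the $G_i$.
\item For large $m$, the element $\sum_{|I|=m}u_{I,1^m}^*\,G\,u_{I,1^m}$ is invertible.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $V_{ij}=(f/q)^{1/2}\ell_i\otimes\ell_j$, a contraction on $L^2$. By \eqref{eqn:leftmult}, $v=V+W$ with $V=V_{11}$ and $W=\beta V_{\bar1\bar1}^*$. By \eqref{eqn:toeplitz},
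\begin{equation}\label{eqn:qcommute}
\ell_{\bar1}^*\ell_1=-\varsigma f\ell_1\ell_{\bar1}^* ,
\end{equation}
so $WV=f_nf_{n+1}VW$ on $\A_n$. Moving every $W$ to the right gives
\begin{equation}\label{eqn:binomial}
v^k=\sum_{r=0}^kV^{k-r}W^rB_{k,r},
\end{equation}
where $B_{k,r}$ is scalar on each $\A_n$, $B_{k,0}=1$ and $0\le B_{k,r}\le\prod_{i\ge1}(1-q^{2i})^{-1}$. The $r$-th term has norm at most $C\beta^r$, so $\|v^k\|\le C$. The adjoint of this term changes lengths by $2r-k$. Under the hypothesis on $y$, only the terms with $r\ge k-s$ contribute to $v^{*k}y$, which gives the second assertion.

(2) By \eqref{eqn:binomial}, $\|Wv^k\|\le C\sum_rq^{2(k-r)}\beta^r\le C\rho^k$ for some $\rho<1$. Hence $v^{k+j}=V^jv^k+O(\rho^k)$ uniformly in $j$. By \eqref{eqn:toeplitz} and \eqref{eqn:qcommute}, $\ell_i^*\ell_1^j=\delta_{i1}\ell_1^{j-1}+O(q^j)$. Taking $j$ about half the exponent, we obtain some $\rho_1<1$ with
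\begin{equation}\label{eqn:Vstar}
V_{ij}^*v^k=\delta_{i1}\delta_{j1}v^{k-1}+O(\rho_1^k),
\end{equation}
and we also see that $\|Xv^k\|\to0$ for every compact operator $X$. In particular
\[
v^{*(k+1)}v^{k+1}=v^{*k}V^*v^{k+1}+O(\rho^k)=v^{*k}v^k+O(\rho^k+\rho_1^k).
\]
So $G$ exists, and \eqref{eqn:monomial} gives $h(G)$.

Modulo compact operators, \eqref{eqn:toeplitz} and $\sum\ell_i\ell_i^*=1-P_0$ express each $V_{ij}^*V_{i'j'}$ as a combination of operators $V_{ab}V_{a'b'}^*$. Thus, up to a compact operator, $p$ is a combination of words in the $V_{ij}$ and $V_{ij}^*$ with all adjoints on the right. By \eqref{eqn:Vstar}, $v^{*(k+s)}p\,v^{k+s'}$ is, up to $o(1)$, a fixed combination of elements $v^{*(k+a)}v^{k+a'}$. These converge to $G_{a'-a}$.

(3) By \eqref{eqn:toeplitz} and \eqref{eqn:qcommute}, $\|\ell_1^{j+1}\xi\|^2\ge\|\ell_1^j\xi\|^2-q^{2j+1}\|\xi\|^2$. Since $q/(1-q^2)<1$ and $\prod_{n\ge1}(f_n/q)>0$, the operators $V^k$ are uniformly bounded below. Put $Z=1\otimes\ell_{\bar1}^*$, acting on $\mc F\otimes\mc F$. Then $\|W\eta\|\le\|Z\eta\|$, and \eqref{eqn:binomial} gives a constant $c_0>0$ with
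\begin{equation}\label{eqn:Gbelow}
\|G^{1/2}\eta\|\ge c_0\|\eta\|-C\|Z\eta\|\qquad(\eta\in L^2).
\end{equation}

Write \eqref{eqn:leftmult} as $u_{i1}=A_i\otimes\ell_1+B_i\otimes\ell_{\bar1}^*$. On $H_n$ we have $\sum A_i^*A_i=f_{n+1}(q+q^{-1}-f_n)=1$ and $\sum B_i^*B_i=\beta f_n\le q$. By \eqref{eqn:qcommute},
\[
Zu_{i1}=\big(-\varsigma A_i\otimes f\ell_1+B_i\otimes\ell_{\bar1}^*\big)Z ,
\]
and the column formed by the operators in parentheses has norm at most $q+\sqrt q<1$. Therefore
\[
\sum_I\|Zu_{I,1^m}\eta\|^2\le(q+\sqrt q)^{2m}\|\eta\|^2,\qquad\text{while}\qquad\sum_I\|u_{I,1^m}\eta\|^2=\|\eta\|^2 .
\]
Together with \eqref{eqn:Gbelow}, this proves (3).
\end{proof}

The element $G_i$ has degree $\beta^{-2i}$, and $v^{*i}G_i=G=G_{-i}v^i$ for $i\ge0$. In particular the $G_i$ are orthogonal and $\inf_{i\ge0}\|G_i\|_2>0$.

The next lemma will let us replace $G$ by the identity. A \emph{marker} is a monomial $\m=\hat u_{IJ}$ which begins and ends with $w$, and for which the words $1I1$ and $1J1$ are reduced.

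\begin{lem}\label{lem:markers}
Let $\gamma\in\Gamma_F$ and $\eps>0$. There are an element $K\in M$ of degree $1$ with $\|K-1\|<\eps$, and finite families of markers $\m_a,\m_a'$, integers $s_a,s_a'$ and homogeneous elements $p_a\in\A$, such that for large $n$ the elements
\[
g_n=\sum_a\m_av^{n+s_a}p_a,\qquad g_n'=\sum_a\m_a'v^{n+s_a'}p_a
\]
are homogeneous of degrees $\beta^{-2n}$ and $\beta^{-2n}\gamma/\deg w$. For each $i\in\Z$ they satisfy, in norm as $n\to\infty$,
\[
g_n^*G_ig_n\to\delta_{i0}K,\qquad g_n'^*G_ig_n'\to\delta_{i0}K,\qquad g_n'^*G_ig_n\to0 .
\]
\end{lem}

\begin{proof}
The invertible element in Lemma \ref{lem:powers}(3) is a norm limit of polynomials of degree $1$. Approximate its inverse square root by such a polynomial $p$, and let the $p_a$ be the elements $u_{I,1^m}\,p$. Then $K=\sum p_a^*Gp_a$ is as close to $1$ as we wish.

Replacing an index $\bar1$ of $u_{ij}$ by $1$ changes the degree by a factor $\beta^{-2}$. So the degrees of the $u_{ij}$ with $i,j\ne\bar1$ generate $\Gamma_F/\beta^{2\Z}$ as a semigroup. Considering the markers $wv\hat u_{i_1j_1}v\cdots v\hat u_{i_rj_r}v^sw$, $s\ge1$, we see that each class in $\Gamma_F/\beta^{2\Z}$ contains the degrees of infinitely many markers. We can therefore choose pairwise distinct $\m_a,\m_a'$, and integers $s_a,s_a'$, that give the stated degrees.

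It remains to show that, for markers $\m,\m'$ and $i\ge0$, the limit of
\[
v^{*(n+s)}\m^*G_i\,\m'v^{n+s'}
\]
is zero unless $i=0$ and $\m=\m'$, and equals $G$ if $i=0$, $\m=\m'$ and $s=s'$. The case $i<0$ then follows by taking adjoints. We may replace $G_i$ by $v^{*l}v^{l+i}$ and let $l\to\infty$ afterwards. By Lemma \ref{lem:powers}(2) and homogeneity, the limit in $n$ has the form $\lambda G_j$. Increasing $s$ or $s'$ by $|j|$ turns it into $\lambda G$. Applying $h$, we get
\[
\lambda(1-q^2)=\lim_n\big\langle v^l\m v^{n+s},\,v^{l+i}\m'v^{n+s'}\big\rangle .
\]
The two monomials are orthogonal unless they are the same word, which forces $i=0$ and $\m=\m'$. If they are the same word, then $\lambda=1$ by \eqref{eqn:monomial}.
\end{proof}

\subsection{The derivative of a long word}

Put $y_k=\beta^{-k}v^{*k}wv^k$. This is a monomial $\hat u_{II}$ with $I=\bar1^k21^k$ reduced. Define
\[
\Lambda_k(y\otimes y')=\beta^k\,yv^k\otimes v^{*k}w^*y' .
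\]
By \eqref{eqn:degree} the operators $\Lambda_k$ are uniformly bounded on $L^2\otimes L^2$. They commute with the bimodule structure. They tend to zero strongly, since $\|v^{*k}\|_2\le\beta^k$.

\begin{lem}\label{lem:longword}
Let $\partial$ be the derivation of Section \ref{section:flows}. There are scalars $\lambda_{ij},\lambda_{ij}'$ such that, in $L^2\otimes L^2$,
\[
\Lambda_k\partial y_k\to\sum_{i,j}\lambda_{ij}\,G_i\otimes G_j,\qquad\Lambda_k\partial y_k^*\to\sum_{i,j}\lambda_{ij}'\,G_i\otimes G_j .
\]
Moreover, for fixed $z\in\A$, both $\Lambda_k((\partial z)y_k)$ and $\Lambda_k(y_k\partial z)$ tend to zero, and the same holds with $y_k^*$ in place of $y_k$.
\end{lem}

\begin{proof}
The element $y_k^*$ is obtained from $y_k$ by replacing $w$ with $w^*$, which is a multiple of $\hat u_{\bar2\bar2}$. So the same proof applies to both.

Let $w'\in\{w,w^*\}$ and $m<i\le k$. We claim that
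\begin{equation}\label{eqn:nocancel}
\begin{aligned}
\|v^{*k}y\|_2&\le C\beta^{k-m}\|y\|_2&&\text{for }y\in\A_{\le m}\,v^{*i}w'v^k,\\
\beta^k\|yv^k\|_2&\le C\beta^{k-m}\|y\|_2&&\text{for }y\in v^{*k}w'v^i\,\A_{\le m}.
\end{aligned}
\end{equation}
In the first case $y\in\A_{\le n}$ with $n=m+i+k+1$. The element $v^{*k}y$ is a combination of monomials $u_{IJ}$ with $J=\bar1^kJ'\bar1^ij1^k$, where $|J'|\le m$ and $j\in\{2,\bar2\}$. Since $i>m$, the letter $j$ is not cancelled, and $J$ has reduced length at least $2k+i+1-m=n+k-2m$. Now apply Lemma \ref{lem:words}(1) and Lemma \ref{lem:powers}(1). The second case follows from the first by taking adjoints of homogeneous components and using \eqref{eqn:degree}.

Write $\partial y_k=\sum_m\sum_{|j|\le k}\zeta_{m,j}$, where $\zeta_{m,j}=\partial_{m,k+1+j}\,y_k$. Thus $j=0$ is the position of the middle letter. By Lemma \ref{lem:pieces}, $\|\zeta_{m,j}\|\le Ce^{-\theta m}$. If $j<-m-3$, the second leg of $\zeta_{m,j}$ lies in $\A_{\le m+1}v^{*(|j|-1)}wv^k$. If $j>m+3$, its first leg lies in $v^{*k}wv^{j-1}\A_m$. By \eqref{eqn:nocancel}, the total contribution of these terms to $\Lambda_k\partial y_k$ has norm at most
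\[
Ck\sum_me^{-\theta m}\min\{1,\beta^{k-m}\}\longrightarrow0 .
\]

The terms with $|j|\le m+3$ have a summable bound that is independent of $k$, so we may treat them one at a time. For fixed $m$ and $j$, the vector $\Lambda_k\zeta_{m,j}$ is a finite sum of tensors
\[
v^{*(k-|j|)}p\,v^k\otimes v^{*k}w^*p'\,v^{k-|j|},
\]
where $p,p'\in\A$ do not depend on $k$. By Lemma \ref{lem:powers}(2) it converges to an element of the span of the $G_i\otimes G_{i'}$. This proves the first assertion.

Finally, $\partial z$ is a finite sum of vectors $\kappa(\eta)z'$ with $\eta\in L^2$ and $z'\in\A$. Applying $\mathsf U^{-1}$ and using invariance of $h$, we find
\[
\|\kappa(\eta)z'y_k\|=\|\eta\|\,\|z'y_k\|_2,\qquad\|y_k\kappa(\eta)\|=\|\Delta(y_k)(\eta\otimes1)\|=\|y_k\|_2\|\eta\| .
\]
Both are at most $C\|\eta\|$, uniformly in $k$. So we may assume that $\eta\in\A$, and then \eqref{eqn:nocancel} with $i=k$ gives the last assertion.
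\end{proof}

\subsection{The rotation}

\begin{prop}\label{prop:rotation}
Let $c$ be a generalized circular element of degree $\gamma\in\Gamma_F$, and let $\eps>0$. There are $x\in\A$ and a state-preserving automorphism $\alpha$ of $(M,h)*W^*(c)$ such that
\[
\|\alpha(x)-c\|_2<\eps,\qquad\|\alpha(u_{ij})-u_{ij}\|_2<\eps\quad(1\le i,j\le N).
\]
\end{prop}

\begin{proof}
We make four choices, in this order. We apply Lemma \ref{lem:markers} with a small tolerance $\eps_1$. We apply Theorem \ref{thm:cocycle} with a small tolerance $\eps_2$. We then take $n$ large, and finally $k$ large. Below, $C_1$ denotes constants which may depend on the first choice but not on the others. Put $g=g_n$, $g'=g_n'$ and
\[
b'=v^kg,\qquad b=wv^kg',\qquad x=\beta^{-k-n}b'^*b=\beta^{-n}g^*y_kg' .
\]
Then $\deg b'=\beta^{-2(k+n)}$ and $\deg b=\gamma\deg b'$. Let $\delta$, $\chi$, $D$ and $\alpha_t$ be as in Proposition \ref{prop:flow}. Note that
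\begin{equation}\label{eqn:delta}
\delta(z)=\beta^n(\Lambda_k\partial z)\,\#\,(gcg'^*).
\end{equation}

\emph{Step 1: the generators.} Since $\Lambda_k\to0$ strongly, $\|Du_{ij}\|_2\to0$ as $k\to\infty$.

\emph{Step 2: $Dc$ is close to $-x$.} By \eqref{eqn:adjoint}, the element $\chi_k:=\partial^*(\beta^{-k}v^{*k}\otimes wv^k)$ satisfies
\[
\chi_k-y_k=\beta^{-k}\big(v^{*k}z-z'^*wv^k\big),\qquad z=(L-1)(wv^k),\quad z'=L(v^k).
\]
The operator $\ell_2\ell_2^*$ fixes $e_{21^k}$ and kills $e_{1^k}$. So $z\in u(H_{k+1},e_{21^k})$ and $z'\in u(H_k,e_{1^k})$ have $L^2$-norm at most $\eps_2$. They are homogeneous, and $\|z'^*\|_2\le\beta^k\eps_2$. Lemma \ref{lem:words}(2) gives
\begin{equation}\label{eqn:chik}
\|\chi_k-y_k\|_2\le C\eps_2,\qquad\beta^{-n}\|g^*(\chi_k-y_k)g'\|_2\le C_1\eps_2 ,
\end{equation}
where $C$ depends only on $F$. For the second bound, expand $g$ and $g'$ as in Lemma \ref{lem:markers}. After the fixed outer factors $p_a^*$ and $p_{a'}$ are removed, each term is a product of six factors $u(\,\cdot\,,e_J)$ whose words $J$ have a reduced concatenation, and the first factor has norm $\|v^{*(n+s_a)}\|_2\le C_1\beta^n$.

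By \eqref{eqn:Lcommutator}, both $L(b')-L(v^k)g$ and $L(b)-L(wv^k)g'$ have operator norm $o(\beta^k)$. As $b$ and $b'$ are bounded, $\chi-\beta^{-n}g^*\chi_kg'\to0$ as $k\to\infty$. Hence
\[
\limsup_k\|Dc+x\|_2\le C_1\eps_2 .
\]

\emph{Step 3: $Dx$ is close to a multiple of $c$.} By \eqref{eqn:delta}, the Leibniz rule and Lemma \ref{lem:longword}, as $k\to\infty$,
\[
\delta(x)\to\sum_{i,j}\lambda_{ij}\,(g^*G_ig)\,c\,(g'^*G_jg'),\qquad\delta(x^*)\to\sum_{i,j}\lambda_{ij}'\,(g'^*G_ig)\,c\,(g'^*G_jg).
\]
The terms of each series are orthogonal, by their degrees. Each element in parentheses has $L^2$-norm at most $C_1$ times that of the $G_i$ it contains. For $i\ge0$ this holds because $g$, $g'$ and the $G_i$ are bounded and $\inf_{i\ge0}\|G_i\|_2>0$. For $i<0$ it follows by taking adjoints and using \eqref{eqn:degree}. By Lemma \ref{lem:markers} and dominated convergence, the two series tend to $\lambda_{00}KcK$ and $0$ as $n\to\infty$.

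To evaluate $\lambda_{00}$, we use \eqref{eqn:monomial} and \eqref{eqn:chik}:
\[
\lambda_{00}(1-q^2)^2=\lim_k\langle1\otimes1,\Lambda_k\partial y_k\rangle=\lim_k\langle\chi_k,y_k\rangle=1-q^2+O(\eps_2).
\]
So, with $\sigma=(1-q^2)^{-1/2}$,
\[
\limsup_n\ \limsup_k\|Dx-\sigma^2c\|_2\le C(\eps_1+\eps_2),
\]
where $C$ depends only on $F$ and $\gamma$.

\emph{Step 4: conclusion.} For any $\eps'>0$, we can therefore make the four choices so that
\[
\|Du_{ij}\|_2<\eps',\qquad\|Dc+x\|_2<\eps',\qquad\|Dx-\sigma^2c\|_2<\eps' .
\]
The elements $x_\pm=x\pm i\sigma c$ satisfy $\|Dx_\pm\pm i\sigma x_\pm\|_2<(1+\sigma)\eps'$. Since $\alpha_t$ is isometric on $L^2$,
\[
\|\alpha_t(x_\pm)-e^{\mp i\sigma t}x_\pm\|_2\le(1+\sigma)\eps't,\qquad\|\alpha_t(u_{ij})-u_{ij}\|_2\le\eps't\qquad(t\ge0).
\]
At $t=\pi/(2\sigma)$ this gives $\|\alpha_t(x)-\sigma c\|_2\le\pi\eps'$. Take $\alpha=\alpha_t$ and replace $x$ by $x/\sigma$.
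\end{proof}

\section{Free absorption}\label{section:absorption}

We can now prove the main theorem. The category argument is that of \cite[Section 1.1]{Sh26}, adapted to almost-periodic states.

\begin{thm}\label{thm:main}
Let $N\ge3$, and let $F\in\mathrm{GL}_N(\C)$ be a non-unitary matrix with $F\bar F=\pm1$. For every $\eps>0$ there is a state-preserving $*$-isomorphism
\[
\pi:\big(L^\infty(O_F^+),h\big)\longrightarrow\big(L^\infty(O_F^+),h\big)*\big(T_{\Gamma_F},\varphi\big)
\]
such that $\|\pi(u_{ij})-u_{ij}\|_2<\eps$ for all $i,j$.
\end{thm}

\begin{proof}
Let $(P,\varphi)$ be the free product, and let $c_1,c_2,\dots$ be the free generalized circular generators of $T_{\Gamma_F}$. Consider the state-preserving embeddings $\pi:M\to P$ that preserve degrees, with the metric $\sum_{i,j}\|\pi(u_{ij})-\pi'(u_{ij})\|_2$. By \eqref{eqn:degree}, this metric induces pointwise convergence in $L^2$. It is complete. Indeed, along a Cauchy sequence the images of the $u_{ij}$ converge $*$-strongly, and the limits have the same degrees and the same joint distribution as the $u_{ij}$. Let $\mc E$ be the closure of the set of restrictions to $M$ of state-preserving automorphisms of $P$.

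We claim that for each $m$ there are automorphisms $\alpha$, with $\alpha|_M$ arbitrarily close to the inclusion, for which $c_1,\dots,c_m$ are arbitrarily close to $\alpha(M)$ in $L^2$. To see this, apply Proposition \ref{prop:rotation} successively to $c_1,\dots,c_m$. We obtain elements $x_j\in\A$ and automorphisms $\alpha_j$ of $M*W^*(c_j)$, which we extend by the identity on the other generators. We choose $\alpha_j$ so that it moves the $u_{ab}$ and $x_1,\dots,x_{j-1}$ very little. Then $\alpha=\alpha_1\cdots\alpha_m$ satisfies
\[
\alpha(x_j)\approx\alpha_1\cdots\alpha_j(x_j)\approx\alpha_1\cdots\alpha_{j-1}(c_j)=c_j ,
\]
which proves the claim.

The algebra $\alpha(M)$ is invariant under the modular group, so there is a state-preserving conditional expectation onto it. The image of $c_j$ under this expectation is close to $c_j$, has the same degree, and has no larger norm. By \eqref{eqn:degree}, any given polynomial in $\A$ and the $c_j,c_j^*$ can therefore be brought arbitrarily close to $\alpha(M)$. The same then holds for any given vector of $L^2(P)$.

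For $X\in L^2(P)$ and $r>0$, the set
\[
\mc O(X,r)=\{\pi\in\mc E:\operatorname{dist}(X,\pi(M))<r\}
\]
is open. It is also dense. Given a state-preserving automorphism $\alpha_0$, choose $\alpha$ as above for the vector $\alpha_0^{-1}(X)$. Then $\alpha_0\alpha|_M$ lies in $\mc O(X,r)$ and is close to $\alpha_0|_M$. By the Baire category theorem, the embeddings $\pi\in\mc E$ for which $\pi(M)$ is dense in $L^2(P)$ form a dense subset of $\mc E$. For such a $\pi$, the state-preserving conditional expectation onto $\pi(M)$ is the identity, so $\pi(M)=P$. Since the inclusion belongs to $\mc E$, the theorem follows.
\end{proof}

\begin{cor}\label{cor:dichotomy}
Let $N\ge3$ and let $F\in\mathrm{GL}_N(\C)$ satisfy $F\bar F=\pm1$. The following conditions are equivalent.
\begin{enumerate}
\item $F$ is not unitary.
\item $L^\infty(O_F^+)\cong L^\infty(O_F^+)*L(\F_\infty)$, where the free product is taken with respect to the Haar state and the trace.
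\item $L^\infty(O_F^+)$ is a free product of two diffuse von Neumann algebras with respect to faithful normal states.
\end{enumerate}
\end{cor}

\begin{proof}
Since $T_{\Gamma_F}\cong T_{\Gamma_F}*L(\F_\infty)$, Theorem \ref{thm:main} shows that (1) implies (2). If (2) holds, then writing $L(\F_\infty)=L(\F_\infty)*L(\F_\infty)$ gives (3).

Suppose that $F$ is unitary. Then $L^\infty(O_F^+)$ is a II$_1$ factor \cite{VaVe}. It is strongly $1$-bounded \cite{BrVe,El} and Connes embeddable (see \cite{BrCoVe,Ch} and \cite[Section 3.1]{El}). If it were a free product as in (3), both states would be traces, since otherwise the free product has type III \cite{Ue}. But a tracial free product of two diffuse Connes embeddable algebras is not strongly $1$-bounded \cite{Ju,Ha}. So (3) implies (1).
\end{proof}

\begin{rem}
Let $\mc S$ be the free family of generalized circular and semicircular elements which approximates the rescaled generators of $O_F^+$ in \cite{BrKi}. Its members have degrees in $\Gamma_F$, so $T_{\Gamma_F}*W^*(\mc S)\cong T_{\Gamma_F}$ by \cite[Section 6]{Sh}. For non-unitary $F$, Theorem \ref{thm:main} therefore gives $L^\infty(O_F^+)\cong L^\infty(O_F^+)*W^*(\mc S)$. The theorem also makes the structure theory of free products available. For instance, fullness and the type classification follow from \cite{Ue}, without the restriction on $F$ made in \cite{VaVe}.
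\end{rem}

\begin{rem}
The hypothesis $N\ge3$ cannot be removed, since for $N=2$ we have $O_F^+\cong SU_q(2)$ for some $q$, and $L^\infty(O_F^+)$ is amenable. The proof of Proposition \ref{prop:surjective} remains valid in that case. What fails is the inequality $q\|Q\|<1$, and the existence of a third index with which to form markers.
\end{rem}

\begin{rem}\label{rem:open}
Theorem \ref{thm:main} does not identify $L^\infty(O_F^+)$ with $T=T_{\Gamma_F}$, but it shows that a stable isomorphism would suffice. Suppose that $(M,h)*(B,\omega)\cong(T,\varphi)$ for some $(B,\omega)$. Since $T$ is isomorphic to its own countably infinite free power,
\[
T\cong(M*B)^{*\infty}\cong M*(B*M)^{*\infty}\cong M*T\cong M .
\]
Thus, for non-unitary $F$, the pair $(L^\infty(O_F^+),h)$ is a free Araki-Woods factor with its free quasi-free state as soon as it is freely complemented in $(T_{\Gamma_F},\varphi)$.
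\end{rem}

\end{document}
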